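\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ine}{Ine}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newcommand{\thmref}[1]{Theorem \ref{#1}}
\newcommand{\propref}[1]{Proposition \ref{#1}}
\newcommand{\lemref}[1]{Lemma \ref{#1}}
\newcommand{\coref}[1]{Corollary \ref{#1}}
\newcommand{\questionref}[1]{Question \ref{#1}}

\def \A{{\mathbb A}}
\def \P{{\mathbb P}}
\def \BC{{\mathbb C}}
\def \BQ{{\mathbb Q}}
\def \BZ{{\mathbb Z}}
\def \BK{{\mathbb K}}
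\def \QB{{\overline{\mathbb Q}}}
\def \CF{{\mathcal F}}
\def \CX{{\mathcal X}}
\def \isom{\cong}
\def \wt#1{{\widetilde{#1}}}

\begin{document}

\title{On the Isomorphism Problem for Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Statement of Results}\label{s1}

\subsection{Introduction}

The isomorphism problem asks for an algorithm that reads the equations
of two algebraic varieties and tells whether they are isomorphic. For
smooth projective curves over an algebraically closed field of
characteristic zero, such an algorithm exists. In genus one we compare
$j$-invariants. In higher genus we use elimination to test whether the
tricanonical models are projectively equivalent.

Beyond curves, there is in general no preferred polarization and hence
no evident bound on the degree of an isomorphism. The following question
was put to B. Poonen by B. Totaro in 2007 (see \cite{P1} and \cite{P2}).

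\begin{question}[Totaro]\label{q1}
Is the isomorphism problem for algebraic varieties undecidable?
\end{question}

Poonen states the problem over $\QB$ in \cite{P2} and notes that the
answer was not known over any field. For complex varieties, it is
understood as in \cite{P1} that the coefficients of the equations lie in
an explicitly given finitely generated subfield of $\BC$.

The results we have found in the literature give algorithms in special
cases, over $\QB$. Totaro treated varieties of general type
\cite[Remark 12.3]{P2}. T. Yasuda treated projective schemes of
dimension one, smooth projective varieties with $K_X$ or $-K_X$ big, and
K3 surfaces with finite automorphism groups \cite{Y}. Some neighboring
problems are known to be undecidable: whether an automorphism maps a
given point into a given subvariety \cite{P1}, and whether one variety
embeds in another \cite{K-C}.

In this paper we show that the isomorphism problem over $\BC$ is
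undecidable, and that this already happens for smooth projective
rational surfaces.

\subsection{Undecidability in dimension two}

Let $\BK\subset\BC$ be the algebraic closure of $\BQ(t)$, where $t$ is a
transcendental number. Two varieties over $\BK$ are isomorphic over
$\BC$ if and only if they are isomorphic over $\BK$, by the
Nullstellensatz. Our main result realizes the word problem of a group by
blowing up one variable point on a fixed surface.

\begin{thm}\label{t1}
Let $Q = \langle a, b \mid r_1, r_2, ..., r_m\rangle$ be a finitely
presented group on two generators. There exist a smooth projective
rational surface $Z$ over $\BK$, a smooth rational curve $C\subset Z$
and a computable map $w\mapsto c_w$ from the free group on $a$ and $b$
to $C(\BK)$ with the following property. If $X_w$ is the blowup of $Z$
at $c_w$, then
\begin{equation}\label{t1:e1}
X_w\isom X_{w'} \quad\Leftrightarrow\quad w = w' \text{ in } Q.
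\end{equation}
\end{thm}

By the theorem of Novikov and Boone and the embedding theorem of Higman,
Neumann and Neumann, some such $Q$ has an unsolvable word problem
\cite[Chap. IV]{L-S}. This gives the following.

\begin{cor}\label{cor1}
There is a smooth projective rational surface $X$ over $\BK$ such that
no algorithm decides whether a given smooth projective rational surface
over $\BK$ is isomorphic to $X$. The isomorphism problem for smooth
complex projective varieties of dimension $d$ is undecidable for every
$d\ge 2$.
\end{cor}

Indeed, equations for $X_w$ can be computed from $w$ and we may take
$X = X_1$. For $d > 2$ we use $X_w\times A$ with $A$ a fixed abelian
variety of dimension $d-2$; the surface $X_w$ is recovered as a fiber of
the Albanese map.

The bound $d\ge 2$ is sharp by what we said about curves. On the other
hand, our proof needs the transcendental number $t$, and we do not
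settle the problem for surfaces defined over $\QB$ (see
\questionref{q2}).

The group theory behind \thmref{t1} is K. Mihailova's observation
\cite{Mi} that the word problem of $Q$ is a membership problem for a
finitely generated subgroup of a product of two free groups. Two pieces
of geometry are needed to make use of it. We must find a surface whose
automorphisms act on the tangent directions at two fixed points exactly
through Mihailova's group. And after blowing up two such directions, we
must show that no new isomorphisms have appeared. These are the subjects
of the next two theorems.

\subsection{Automorphisms with prescribed differentials}\label{s1:ss3}

We fix once and for all a smooth cubic surface $Y\subset\P^3$ over $\QB$
and a smooth plane section $D\subset Y$ such that $j(D)\ne 0, 1728$ and
\begin{equation}\label{s1:e1}
\text{the restriction } \Pic(Y)\to \Pic(D) \text{ is injective.}
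\end{equation}
To obtain such a pair, blow up $\P^2$ at six points of a smooth cubic
curve whose classes, together with that of a line section, are linearly
independent. This is possible because an elliptic curve has infinite
rank over $\QB$ \cite{F-J}. We take a flex $o$ of the plane cubic
$D\subset \P^3$ as the origin of the group law. The proper transform of
$D$ on a blowup of $Y$ is again called $D$.

\begin{defn}\label{defn1}
For a blowup $S$ of $Y$ at points of $D$, the {\it inertia group\/}
$\Ine(S)$ consists of the automorphisms of $S$ that fix $D$ pointwise.

A {\it frame\/} at a point $q\in Y$ is an isomorphism from $\P^1$ to the
line $\P(T_q Y)$ of tangent directions at $q$. The frames form a
principal $\PGL_2$-bundle $\CF\to Y$. We let $M = \CF\times\CF$, on
which $\PGL_2\times\PGL_2$ acts from the right.
\end{defn}

A birational map acts on the frames at any point where it is a local
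isomorphism, and this commutes with the right action.

\begin{thm}\label{t2}
Let $\beta_1, ..., \beta_n \in \SL_2(\QB[s])\times\SL_2(\QB[s])$ satisfy
$\beta_i(0) = 1$ and let $\overline{F}\in M(\QB)$. Then there exist a
smooth irreducible curve $B$ over $\QB$, a point $0\in B$ and morphisms
\begin{equation}\label{t2:e1}
s: B\to \A^1,\quad F = (F_1, F_2): B\to M,\quad x_1, ..., x_l: B\to D
\end{equation}
with $l > 3$, $s(0) = 0$, $F(0) = \overline{F}$ and $x_j(0) = o$ for all
$j$, which have the following properties when regarded as points over
$\overline{\QB(B)}\isom\BK$.
\begin{enumerate}
\item $s$ is nonconstant and the $x_j$ are distinct and nonconstant.
\item $F_1$ and $F_2$ are frames at two distinct points
$q_1, q_2\not\in D$.
\item Let $S$ be the blowup of $Y_\BK$ at $x_1, ..., x_l$. Then
$\Ine(S)$ fixes $q_1$ and $q_2$ and
\begin{equation}\label{t2:e2}
\Ine(S)\cdot F = F\cdot \langle \beta_1(s), ..., \beta_n(s)\rangle.
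\end{equation}
\end{enumerate}
\end{thm}

Note that $\overline{F}$ is allowed to lie over $D\times D$. This is the
case we will use.

\begin{rem}\label{rem1}
The idea of making many birational maps regular at the same time, by
having them fix a cubic curve that carries all their base points, is due
to J. Blanc \cite{B}. Our maps are words in the classical involutions of
a cubic surface studied by Yu. Manin \cite{Ma}, and we determine
$\Ine(S)$ by the descent on degrees familiar from that theory.
\end{rem}

\subsection{Limit periods}

J. Lesieutre used blowups along points and tangent directions to cut an
automorphism group down to a stabilizer \cite{L}. He points out there
that it is unclear how to exclude new automorphisms on such a blowup of
a rational surface, and he passes to higher dimensions instead. We meet
the same difficulty. The curve $D$ is intrinsic to $S$, being its only
anticanonical divisor. But once $q_1$ and $q_2$ are blown up, there is
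no anticanonical divisor at all.

Our remedy is to degenerate $X_w$ until an anticanonical curve
reappears, and to show that the resulting periods depend only on the
general fiber.

\begin{defn}\label{defn2}
Let $R$ be the local ring of a closed point on a smooth curve over $\QB$
and let $X$ be a smooth projective surface over its fraction field. An
{\it anticanonical degeneration\/} of $X$ is a pair $(\CX, E)$, where
$\CX$ is smooth and projective over $R$ with generic fiber $X$ and
$E$ is a smooth irreducible anticanonical divisor on the central fiber
$X_0$. Its {\it limit period\/} is the restriction map
\begin{equation}\label{defn2:e1}
\varphi: \Pic(X)\isom\Pic(\CX)\to\Pic(E).
\end{equation}
We write $\rank\varphi$ for the rank of the image of $\varphi$.
\end{defn}

\begin{thm}\label{t3}
Let $X$ be obtained from $\P^2$ over the fraction field of $R$ by
blowing up $k$ rational points, which may be infinitely near. Let
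$(\CX_1, E_1)$ and $(\CX_2, E_2)$ be two anticanonical degenerations of
$X$ over $R$ whose limit periods satisfy
\begin{equation}\label{t3:e1}
\rank\varphi_i > \max\left(10, \frac{k}{2} + 4\right)
\end{equation}
for $i = 1,2$. Then there is an isomorphism $\psi: E_1\to E_2$ such that
$\varphi_1 = \psi^*\circ\varphi_2$.
\end{thm}

\begin{rem}\label{rem2}
Restriction to an anticanonical curve is a standard tool for surfaces
that have one (see \cite{H} and \cite{Mc}). The point of \thmref{t3} is
that $X$ need not have one. The proof rests on the fact that a limit of
rational curves cannot contain the elliptic curve $E$. This fact was
used by T. de Fernex to study negative curves on very general blowups of
$\P^2$ \cite{dF}. We combine it with the uniqueness of stable limits of
point configurations \cite[Chap. 3]{MFK}, which we check by hand.
\end{rem}

\subsection{Some questions}

\begin{question}\label{q2}
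Is the isomorphism problem undecidable for smooth projective surfaces
over $\QB$?
\end{question}

One could try to replace the degeneration over $B$ by reduction modulo a
prime. However, the limit period would then take its values in
$\Pic(E)$ for a curve $E$ over $\overline{\mathbb F}_p$. This group has
rank one, so both \eqref{t3:e1} and our later use of the period fail.

The Picard number of our surfaces grows linearly with the number of
relators of $Q$, and we have made no effort to keep it small.

\begin{question}\label{q3}
What is the least Picard number for which the isomorphism problem for
complex rational surfaces is undecidable?
\end{question}

\subsection{Conventions}

\begin{enumerate}
\item An algorithm is a Turing machine. The field $\BK$ is computable,
and a projective variety over $\BK$ is given by homogeneous equations.
\item A point of $D(\BK)$ is {\it constant\/} if it lies in $D(\QB)$.
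Points of $D(\BK)$ are {\it independent\/} if no nontrivial integral
combination of them is constant.
\item $H$ is the hyperplane class of $Y$ and also its pullback to any
blowup of $Y$.
\end{enumerate}

\section{Proof of \thmref{t2}}\label{s2}

\subsection{Involutions of a cubic surface}\label{s2:ss1}

For $p\in D$, let $T_p\subset Y$ be the section of $Y$ by its tangent
plane at $p$. Suppose that $p$ lies on none of the $27$ lines. This
holds if $p$ is nonconstant. It also holds for $p = o$, since a line
$\ell$ through $o$ would give a nonzero class $3\ell - H$ restricting
trivially to $D$, against \eqref{s1:e1}. Then $T_p$ is an irreducible
cubic curve whose only singular point is $p$.

Let $\tau_p$ be the birational involution of $Y$ sending $q$ to the
third point of $Y$ on the line $\overline{pq}$. We recall its classical
properties \cite{Ma}. It is an automorphism of $Y\backslash T_p$. On the
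blowup of $Y$ at $p$, with exceptional curve $e$, it is the covering
involution of the double cover of $\P^2$ given by $|H - e|$, and it
exchanges $e$ with the proper transform of $T_p$. Thus
\begin{equation}\label{s2:ss1:e1}
\tau_p^* e = H - 2e \quad\text{and}\quad \tau_p^* H = 2H - 3e.
\end{equation}
It preserves $D$ and acts on it by $u\mapsto -u-p$.

For a tuple $x = (x_0, x_1, ...)$ of distinct points of $D(\BK)$, let
$S_x$ be the blowup of $Y_\BK$ at these points and let $e_0, e_1, ...$
be the exceptional curves. Let $\Lambda\subset\Pic(S_x)\otimes\BQ$ be
the span of $H, e_0, e_1, ...$; we use this basis to identify the spaces
$\Lambda$ for tuples of the same length. The classes $v_i = H - 3e_i$
satisfy
\begin{equation}\label{s2:ss1:e2}
v_i^2 = -6 \quad\text{and}\quad v_i\cdot H = v_i\cdot v_j = 3
\text{ for } i\ne j.
\end{equation}
The reflection in a class $\alpha\in\Lambda$ with $\alpha^2 = -6$ is
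\begin{equation}\label{s2:ss1:e3}
\rho_\alpha(L) = L + \frac{1}{3}(L\cdot\alpha)\alpha.
\end{equation}
By \eqref{s2:ss1:e1}, $\tau_p^*$ acts on $H$ and $e$ as the reflection
in $H - 3e$.

We will often use the following remark. An isomorphism $S_x\to S_{x'}$
preserving $D$ lifts to the blowups at any further points of $D$ and at
their images, and the lift matches the new exceptional curves.

For $z = (p_1, ..., p_j)\in D^j$, we define
\begin{equation}\label{s2:ss1:e4}
\mu_z = \tau_{-p_j}\circ ...\circ \tau_{-p_1}\circ\tau_o\circ
\tau_{p_1}\circ ...\circ\tau_{p_j}.
\end{equation}
Let $n_0 = 1$ and $n_i = 2^{i-1}$ for $i\ge 1$, so that
$n_j = \sum_{i<j} n_i$ for $j\ge 1$.

\begin{lem}\label{lem1}
Let $p_1, ..., p_j\in D(\BK)$ be independent. Then there is a tuple
$x = (x_0, ..., x_j)$ of distinct points of $D(\BK)$ such that
\begin{enumerate}
\item $x_0, ..., x_j$ generate the same group as $p_1, ..., p_j$, and
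the relations among them are the multiples of $\sum n_i x_i = 0$;
\item $\mu_z$ lifts to an isomorphism $S_x\to S_{-x}$ acting as $-1$ on
$D$;
\item $\mu_z^*$ acts on $\Lambda$ as $\rho_\alpha$, where
$\alpha = \sum n_i v_i$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j = 0$, take $x_0 = o$. Suppose that $x = (x_0, ..., x_{j-1})$,
$\mu$ and $\alpha$ have been found for $(p_1, ..., p_{j-1})$. Put
$p = p_j$ and
\begin{equation}\label{lem1:e1}
x' = (-x_0 - p, ..., -x_{j-1} - p, p).
\end{equation}
These $j+1$ points generate the free abelian group on $p_1, ..., p_j$
and satisfy $\sum n_i x_i' = 0$. Since $n_0 = 1$, every relation is a
multiple of this one. In particular, the points are distinct. The maps
$\tau_p$, $\mu$ and $\tau_{-p}$ lift to isomorphisms
\begin{equation}\label{lem1:e2}
S_{x'}\longrightarrow S_{(x, p)}\longrightarrow S_{(-x, -p)}
\longrightarrow S_{-x'}.
\end{equation}
On $D$, the composite is $u\mapsto -u-p\mapsto u+p\mapsto -u$. On
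$\Lambda$, it induces $\rho_{v_j}\rho_\alpha\rho_{v_j}$. This is the
reflection in $\rho_{v_j}(\alpha)$, which equals $\alpha + n_j v_j$ by
\eqref{s2:ss1:e2}.
\end{proof}

\subsection{The inertia group}\label{s2:ss2}

From now on we use words \eqref{s2:ss1:e4} with $j = 22$. Let
$z_0, z_1, ..., z_n\in D(\BK)^{22}$ be such that their $22(n+1)$
coordinates are independent. \lemref{lem1} attaches to each $z_i$ a
tuple $(x_{i,0}, ..., x_{i,22})$. By part (1) of the lemma, all the
points $x_{i,j}$ are distinct and nonconstant.

Let $S^+$ and $S^-$ be the blowups of $Y_\BK$ at all the points
$x_{i,j}$ and at all the points $-x_{i,j}$, respectively. Each
$\mu_i = \mu_{z_i}$ acts as $-1$ on $D$ and therefore lifts to an
isomorphism $S^+\to S^-$. It acts on $\Lambda$ as the reflection in
\begin{equation}\label{s2:ss2:e1}
\alpha_i = \sum_{j=0}^{22} n_j (H - 3 e_{i,j}).
\end{equation}

\begin{prop}\label{prop1}
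The group $\Ine(S^+)$ is generated by the automorphisms
$\mu_0^{-1}\mu_i$ for $1\le i\le n$.
\end{prop}

\begin{proof}
We first show that a class $L\in\Pic(S^\pm)$ with trivial restriction to
$D$ is a rational combination of the $\alpha_i$. Write
$L = L_Y - \sum m_{i,j} e_{i,j}$ with $L_Y\in\Pic(Y)$. Then
$\sum m_{i,j} x_{i,j}$ is constant, so $m_{i,j} = m_{i,0} n_j$ by
independence and \lemref{lem1}. Hence $3L - \sum m_{i,0}\alpha_i$ lies
in $\Pic(Y)$. Each $\alpha_i$ restricts trivially to $D$, since
$H|_D\sim 3o$ and $\sum_j n_j x_{i,j} = 0$. So
$3L = \sum m_{i,0}\alpha_i$ by \eqref{s1:e1}.

Now take an element of $\Ine(S^+)$ and compose it on the right,
alternately, with maps $\mu_i^{-1}$ and maps $\mu_i$. Each result is an
isomorphism $g: S^\pm\to S^+$ acting as $\pm 1$ on $D$, with matching
signs. Among them choose one for which the nonnegative integer
$g^* H\cdot H$ is least. It suffices to show that the sign is $+$ and
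$g$ is the identity, for then our element is a product of maps
$\mu_i^{-1}\mu_j$.

Let $L = g^* H$. Since $L$ and $H$ have the same restriction to $D$,
\begin{equation}\label{prop1:e1}
L = H + \sum_{i=0}^n c_i\alpha_i
\end{equation}
for some $c_i\in\BQ$. As $L$ is nef, $3c_i = L\cdot e_{i,0}\ge 0$. We
have $\alpha_i\cdot H > 0$, and the choice of $g$ gives
$\rho_{\alpha_i}(L)\cdot H\ge L\cdot H$. Hence $\alpha_i\cdot L\ge 0$
by \eqref{s2:ss1:e3}. Then
\begin{equation}\label{prop1:e2}
0 = L^2 - H^2 = \sum_{i=0}^n c_i\, \alpha_i\cdot (L + H)
\end{equation}
forces all the $c_i$ to vanish. So $g^* H = H$ and $g$ descends to an
automorphism of $Y_\BK$ acting as $\pm 1$ on $D$.

Suppose that the sign is $-$. For a line $\ell\subset Y$, the class
$3(\ell + g^*\ell) - 2H$ restricts trivially to $D$ and so is zero by
\eqref{s1:e1}. This is absurd, because its intersection number with
$\ell$ is not divisible by $3$. So the sign is $+$, and $g$ acts
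trivially on $\Pic(Y)$ by \eqref{s1:e1}. It then descends to an
automorphism of $\P^2$ fixing a cubic curve pointwise, which is the
identity.
\end{proof}

\subsection{A transversality lemma}\label{s2:ss3}

We want the maps $\mu_i$ to take prescribed values on a pair of frames
without losing the independence of the $z_i$. So we study the rational
map
\begin{equation}\label{s2:ss3:e1}
\Phi_F: D^{22}\dashrightarrow M,\qquad \Phi_F(z) = \mu_z(F)
\end{equation}
for $F\in M$. Note that $\dim M = 10$. In this subsection we work with
complex points.

\begin{lem}\label{lem2}
For a general $F\in M$, the map $\Phi_F$ is dominant, and no nonzero
holomorphic $1$-form on $D^{22}$ vanishes on $\ker d\Phi_F$ throughout a
dense open set.
\end{lem}

\begin{proof}
We use a translation invariant coordinate on $D$ to differentiate with
respect to its points. Let $\omega$ be a $2$-form on $Y$ with a simple
pole along $D$ and no other zeros or poles. It is unique up to a scalar,
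also on the blowup of $Y$ at $p\in D$, and taking residues shows that
$\tau_p^*\omega = -\omega$. Hence
\begin{equation}\label{lem2:e1}
\xi_p = \frac{d}{d\epsilon}\bigg|_{\epsilon = 0}
\tau_p\circ\tau_{p+\epsilon}
\end{equation}
is a vector field on $Y\backslash T_p$ that preserves $\omega$. It is
nonzero, since $\tau_p\circ\tau_{p+\epsilon}$ translates $D$ by
$\epsilon$. As $Y$ has no nonzero regular vector field, $\xi_p$ has a
pole along $T_p$. Let $\wt{\xi}_p$ be the vector field that it induces
on $\CF$.

Let $F = (F_1, F_2)$ lie over $(q_1, q_2)$ and define
\begin{equation}\label{lem2:e2}
\eta(p) = \frac{d}{d\epsilon}\bigg|_{\epsilon = 0}
\tau_{-p-\epsilon}\,\tau_{-p}\,\tau_o\,\tau_p\,\tau_{p+\epsilon}(F).
\end{equation}
This is a rational function of $p\in D$ with values in the tangent space
$W$ of $M$ at $\tau_o(F)$. Its two components are
\begin{equation}\label{lem2:e3}
\eta_\nu(p) = (\tau_o)_*\wt{\xi}_p(F_\nu) + \wt{\xi}_{-p}(\tau_o F_\nu)
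\quad\text{for } \nu = 1, 2.
\end{equation}
We claim that
\begin{equation}\label{lem2:e4}
\lambda(\eta(p)) \text{ is nonconstant for every nonzero }
\lambda\in W^\vee.
\end{equation}
By symmetry, we may assume that $\lambda$ is nonzero on the first
summand of $W$. We will show that $\lambda(\eta(p))$ has a pole.

Consider the divisor $I = \{(p, q): q\in T_p\}$ in $D\times Y$. It is
reduced and irreducible, since it is flat over $D$ with integral general
fiber. The equation of the tangent plane at $p$ is quadratic in $p$, so
$I\to Y$ has degree $6$. Thus six distinct curves $T_p$ pass through the
general point $q_1$. They have distinct tangents there; otherwise two of
the six local foliations that they define would coincide, and so would
their leaves.

At these six values of $p$, the only term in \eqref{lem2:e3} that can
have a pole is $(\tau_o)_*\wt{\xi}_p(F_1)$. For the terms with
$\nu = 2$, this holds because $q_2$ is general. For the remaining term,
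we need $\tau_o(q_1)\not\in T_{-p}$. This holds at a general point of
$I$, because for a general $p$ the irreducible curve $\tau_o(T_p)$ has
degree $6$ by \eqref{s2:ss1:e1}, while $T_{-p}$ has degree $3$.

Let $y_1, y_2$ be local coordinates at $q_1$ and let
$\sigma = \sigma_1 dy_1 + \sigma_2 dy_2$ be the contraction of $\omega$
with $\xi_p$. It is a closed $1$-form on $Y$ depending on $p$. The
$1$-jets at $q_1$ of vector fields preserving $\omega$ map
isomorphically onto the tangent space of $\CF$ at $F_1$. Indeed, their
values are arbitrary, and those with value zero have arbitrary traceless
linear parts. Therefore, the contribution of our term to
$\lambda(\eta(p))$ is
\begin{equation}\label{lem2:e5}
\sum_{i,j} A_{ij}\frac{\partial\sigma_j}{\partial y_i}(p, q_1)
+ \sum_i A_i\,\sigma_i(p, q_1)
\end{equation}
for some constants $A_{ij} = A_{ji}$ and $A_i$, not all zero.

Let $f(p, y)$ be a local equation of $I$ at one of the six points, and
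write $f_i = \partial f/\partial y_i$. Since $q_1$ is general,
$f(p, q_1)$ has a simple zero there. We have $\sigma = \sigma'/f^d$ with
$d\ge 1$ and $\sigma'$ regular and nonzero at the point. Since $\sigma$
is closed, $\sigma' = c(f_1 dy_1 + f_2 dy_2)$ along $I$, where $c\ne 0$.
The leading term of \eqref{lem2:e5} is then
\begin{equation}\label{lem2:e6}
-\frac{dc}{f^{d+1}}\sum_{i,j} A_{ij} f_i f_j.
\end{equation}
Suppose that \eqref{lem2:e5} is regular at all six points. Then the
quadratic form $(A_{ij})$ vanishes on six pairwise nonproportional
vectors $(f_1, f_2)$ and so is zero. The leading term becomes
$c f^{-d}\sum A_i f_i$, and the $A_i$ vanish for the same reason. This
contradiction proves \eqref{lem2:e4}.

Now let $u_1, ..., u_{11}\in D$ be general and let
\begin{equation}\label{lem2:e7}
z = (p_1, ..., p_{22}) = (u_1, u_1, u_2, u_2, ..., u_{11}, u_{11}).
\end{equation}
The involutions in \eqref{s2:ss1:e4} other than $\tau_o$ cancel in
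pairs. So $\Phi_F$ is regular at $z$ with $\Phi_F(z) = \tau_o(F)$, and
\begin{equation}\label{lem2:e8}
\frac{\partial\Phi_F}{\partial p_{2j}}(z) = \eta(u_j)
= -\frac{\partial\Phi_F}{\partial p_{2j-1}}(z).
\end{equation}
By \eqref{lem2:e4}, the vectors $\eta(u_1), ..., \eta(u_{10})$ form a
basis of $W$. Hence $\Phi_F$ is a submersion at $z$ and is dominant.

Suppose that a form $\sum c_i\, dp_i$ with constant coefficients
vanishes on $\ker d\Phi_F$ over a dense open set. By continuity it does
so wherever $\Phi_F$ is a submersion. At $z$ it is therefore
$\lambda\circ d\Phi_F$ for some $\lambda\in W^\vee$, that is,
\begin{equation}\label{lem2:e9}
c_{2j} = -c_{2j-1} = \lambda(\eta(u_j)) \quad\text{for } 1\le j\le 11.
\end{equation}
The first ten equations determine $\lambda$. Keeping $u_1, ..., u_{10}$
fixed and varying $u_{11}$, we find that $\lambda(\eta(p))$ is constant.
So $\lambda = 0$ by \eqref{lem2:e4} and all the $c_i$ vanish.
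\end{proof}

\subsection{Construction of the family}\label{s2:ss4}

\begin{proof}[Proof of \thmref{t2}]
Let $\Omega\subset M\times D^{22}$ be the set of pairs $(F, z)$ such
that $F$ lies over two distinct points of $Y\backslash D$, each
involution $\tau_p$ in \eqref{s2:ss1:e4} is applied at points outside
$T_p$, and $\Phi_F$ is a submersion at $z$. This is an open set defined
over $\QB$, and it is nonempty by \lemref{lem2}.

Let $V'$ be the variety of tuples $(F, s, z_0, z_1, ..., z_n)$ with
$s\in\A^1$, $(F, z_i)\in\Omega$ for all $i$, and
\begin{equation}\label{t2:e3}
\Phi_F(z_i) = \Phi_F(z_0)\cdot\beta_i(s) \quad\text{for } 1\le i\le n.
\end{equation}
It is smooth over $\Omega\times\A^1$ via $(F, z_0, s)$. Since
$\beta_i(0) = 1$, it contains the irreducible subvariety
\begin{equation}\label{t2:e4}
V_0 = \{ (F, 0, z, z, ..., z) : (F, z)\in\Omega \}.
\end{equation}
Let $V$ be the component of $V'$ containing $V_0$.

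The holomorphic $1$-forms of $(D^{22})^{n+1}$ pull back injectively to
$V$. To see this, suppose that $\sum_{i=0}^n \omega_i(z_i)$ vanishes on
$V$. At a point of $V_0$, we can move a single $z_i$ with $i\ge 1$ along
the fiber of $\Phi_F$ without leaving $V$. So $\omega_i$ vanishes on
$\ker d\Phi_F$, and $\omega_i = 0$ by \lemref{lem2}. Then
$\omega_0 = 0$ as well, because $z_0: V\to D^{22}$ is dominant.

Let $\overline{M}$ be a projective compactification of $M$. Let $\wt{V}$
be a projective desingularization of the closure of $V$ in
$\overline{M}\times\P^1\times (D^{22})^{n+1}$. The closure of $V_0$
contains the point with $F = \overline{F}$, $s = 0$ and all the
coordinates of the $z_i$ equal to $o$. Choose a $\QB$-point of $\wt{V}$
over it and call it $0$. Let $B\subset\wt{V}$ be a general complete
intersection curve through $0$ of divisors of large degree. Then $B$ is
smooth and irreducible and meets $V\cap\{s\ne 0\}$. By the Lefschetz
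theorem, holomorphic $1$-forms restrict injectively from $\wt{V}$ to
$B$. It follows that the coordinates of $z_0, ..., z_n$, regarded as
maps $B\to D$, are independent. Finally, shrink $B$ around $0$ so that
$F$ and $s$ take their values in $M$ and $\A^1$.

Let $x_1, ..., x_l$ be the $l = 23(n+1)$ points $x_{i,j}$ of
\ref{s2:ss2}, so that $S = S^+$. They are integral combinations of the
coordinates of the $z_i$ and hence take the value $o$ at $0$. Parts (1)
and (2) of the theorem hold by construction. By \eqref{t2:e3},
\begin{equation}\label{t2:e5}
\mu_0^{-1}\mu_i(F) = F\cdot\beta_i(s)
\end{equation}
for $1\le i\le n$, and part (3) follows from \propref{prop1}.
\end{proof}

\section{Proof of \thmref{t1} and \ref{t3}}\label{s3}

We first deduce \thmref{t1} from \thmref{t2} and \ref{t3}. The proof of
\thmref{t3}, which uses nothing else in the paper, is given in
\ref{s3:ss3}.

\subsection{Construction of $X_w$}\label{s3:ss1}

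Let $G$ be the free group on $a$ and $b$. Following Mihailova, let
$P\subset G\times G$ be generated by $(a, a)$, $(b, b)$ and $(1, r_j)$
for $1\le j\le m$. It contains the diagonal and all the pairs
$(1, v r_j v^{-1})$, so
\begin{equation}\label{s3:ss1:e1}
P = \{ (v, v')\in G\times G : v = v' \text{ in } Q\}.
\end{equation}
Define $\theta: G\to\SL_2(\BZ[s])$ by
\begin{equation}\label{s3:ss1:e2}
\theta(a) = \begin{pmatrix} 1 & s\\ 0 & 1\end{pmatrix}
\quad\text{and}\quad
\theta(b) = \begin{pmatrix} 1 & 0\\ s & 1\end{pmatrix}
\end{equation}
and let $\zeta = (1: \sqrt[3]{2})\in\P^1$. Then
\begin{equation}\label{s3:ss1:e3}
\theta(v)\zeta = \zeta \text{ only if } v = 1.
\end{equation}
Indeed, we may specialize $s$ to $2$. A matrix in $\SL_2(\BZ)$ fixing a
point of degree three is $\pm 1$, while $\theta$ is injective at $s = 2$
by Sanov's theorem \cite{S} and $G$ has no torsion.

Let $\beta_1, ..., \beta_n$ be the images under $\theta\times\theta$ of
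the $n = m+2$ generators of $P$. Put $l = 23(n+1)$, as in the proof of
\thmref{t2}, and $N = l + 7$. Choose points $u_1, ..., u_N\in D(\QB)$
whose classes are linearly independent in
\begin{equation}\label{s3:ss1:e4}
\left(\Pic(D)/\Pic(Y)\right)\otimes\BQ.
\end{equation}
The class of $o$ is zero in this space, so $o, u_1, ..., u_N$ are
distinct. For $\nu = 1, 2$, choose a frame $\overline{F}_\nu$ at $u_\nu$
sending $\zeta$ to the tangent direction of $D$. Apply \thmref{t2} to
these data. Since $s$ is nonconstant, it is transcendental over $\QB$
and \eqref{s3:ss1:e3} remains valid over $\BK$.

Let $Z$ be obtained from $S$ by blowing up the points
$q_1, q_2, u_3, ..., u_N$ and then the point $F_1(\zeta)$ of the
exceptional curve over $q_1$. Let $C\subset Z$ be the exceptional curve
over $q_2$ and let
\begin{equation}\label{s3:ss1:e5}
c_w = F_2(\theta(w)\zeta)\in C.
\end{equation}
The surface $Z$ and the parameterization $F_2$ of $C$ are fixed, so
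$c_w$ is a computable function of $w$.

Suppose that $w = w'$ in $Q$. Then $(1, w'w^{-1})\in P$. By
\eqref{t2:e2}, there is an element of $\Ine(S)$ that fixes $F_1(\zeta)$
and sends $c_w$ to $c_{w'}$. It fixes $u_3, ..., u_N$ and hence lifts to
an isomorphism $X_w\to X_{w'}$. This is one half of \eqref{t1:e1}.

\subsection{Degeneration of $X_w$}\label{s3:ss2}

Conversely, let $f: X_w\to X_{w'}$ be an isomorphism. After replacing
$B$ by a finite cover and $0$ by a point over it, we may assume that $f$
is defined over $\QB(B)$. Let $R$ be the local ring of $B$ at $0$.

We carry out the blowups defining $X_w$ on $Y\times\Spec R$, one section
at a time, and obtain a smooth projective family $\CX_w$. The sections
$x_j$ and $u_3, ..., u_N$ lie on the successive proper transforms of
$D\times\Spec R$, and the $x_j$ all specialize to points over $o$. The
section $q_\nu$ specializes to $u_\nu\in D$, away from the other
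sections. Since $\theta(w) = 1$ at $s = 0$, the direction blown up at
$q_\nu$ specializes to the tangent direction of $D$. So the central
fiber is obtained from $Y$ by blowing up points of $D$ and of its proper
transforms. Therefore, $(\CX_w, D)$ is an anticanonical degeneration of
$X_w$.

We identify $\Pic(X_w)$ with $\Pic(X_{w'})$ using $\Pic(Y)$ and the
total transforms of the exceptional curves. Then the canonical classes
of the two surfaces are the same class $K$, and the two degenerations
have the same limit period $\varphi$. Each surface is a blowup of $\P^2$
at $k = l + N + 8$ points. By \eqref{s1:e1} and the choice of the $u_i$,
\begin{equation}\label{s3:ss2:e1}
\rank\varphi = N + 7 > \max\left(10, \frac{k}{2} + 4\right).
\end{equation}
We regard $(\CX_{w'}, D)$ as a second degeneration of $X_w$ by means of
$f$. Let $\gamma = f^*$, which is an isometry fixing $K$. By
\thmref{t3}, $\varphi\circ\gamma = \psi^*\circ\varphi$ for an
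automorphism $\psi$ of $D$. Since $j(D)\ne 0, 1728$, the map $\psi^*$
acts on $\Pic^0(D)$ by a sign $\epsilon$. Thus
\begin{equation}\label{s3:ss2:e2}
\varphi(\gamma L) = \epsilon\,\varphi(L) \quad\text{for all }
L\in K^\perp.
\end{equation}

For $i\ge 3$, let $U_i$ be the exceptional curve over $u_i$. For
$i = 1, 2$, let $U_i$ be the sum of the total transforms of the two
exceptional curves over $q_i$. The image of $\varphi(L)$ in
\eqref{s3:ss1:e4} is $-\sum (L\cdot U_i)u_i$. So \eqref{s3:ss2:e2} gives
$\gamma L\cdot U_i = \epsilon L\cdot U_i$ for all $L\in K^\perp$, which
means that
\begin{equation}\label{s3:ss2:e3}
\gamma^{-1} U_i - \epsilon U_i = d_i K
\end{equation}
for some $d_i\in\BQ$. Intersecting with $K$, we obtain
\begin{equation}\label{s3:ss2:e4}
(1 - \epsilon)K\cdot U_i = d_i K^2.
\end{equation}
Since $K\cdot U_3 = -1$, the number $d_3$ is an integer by
\eqref{s3:ss2:e3}. If $\epsilon = -1$, then $d_3 K^2 = -2$, which is
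impossible as $K^2 = 9 - k < -2$. Hence $\epsilon = 1$, all the $d_i$
vanish and $\gamma U_i = U_i$ for all $i$.

Each $U_i$ is supported on exceptional curves and so is the only
effective divisor in its class. Hence $f^* U_i = U_i$ as divisors, and
$f$ descends to an automorphism $g$ of $S$ fixing
$q_1, q_2, u_3, ..., u_N$. The two components of $U_1$ have different
multiplicities, as do those of $U_2$, so $f$ also respects the order of
the blowups over $q_1$ and $q_2$. Consequently the differential of $g$
fixes $F_1(\zeta)$ and sends $c_w$ to $c_{w'}$.

On $S$ we have $D^2 = 3 - l < 0$, so $D$ is the only anticanonical
divisor and $g(D) = D$. An automorphism of a curve of genus one with
more than four fixed points is the identity. So $g\in\Ine(S)$. By
\eqref{t2:e2}, there exists $(v, v')\in P$ such that
\begin{equation}\label{s3:ss2:e5}
\theta(v)\zeta = \zeta \quad\text{and}\quad
\theta(v' w)\zeta = \theta(w')\zeta.
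\end{equation}
By \eqref{s3:ss1:e3}, $v = 1$ and $v' = w'w^{-1}$. Then $w = w'$ in $Q$
by \eqref{s3:ss1:e1}, and \thmref{t1} is proved.

\subsection{Proof of \thmref{t3}}\label{s3:ss3}

Let $h\in\Pic(X)$ be the pullback of a line under $X\to\P^2$. Let
$e_1, ..., e_k$ be the total transforms of the exceptional curves and
let $y_j\in\P^2$ be the image of $e_j$. The classes $h, e_1, ..., e_k$
generate $\Pic(X)$. The next lemma shows that every anticanonical
degeneration can be read off from this one plane model, even when $h$ is
not nef on the central fiber.

\begin{lem}\label{lem3}
Let $(\CX, E)$ be an anticanonical degeneration of $X$ with limit period
$\varphi$. Use an $R$-basis of the lattice
$V = H^0(\CX, h)\subset H^0(X, h)$ as homogeneous coordinates on $\P^2$.
Then $V$ restricts to the complete linear series of $\varphi(h)$, which
embeds $E$ as a plane cubic. Each $y_j$ specializes to the point of this
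cubic whose class is $\varphi(e_j)$.
\end{lem}

\begin{proof}
By adjunction, $E$ has genus one. We use the following standard fact
\cite[II.2.2]{K}: if all the geometric components of a curve on $X$ are
rational, then so are all the components of its limit on $X_0$. In
particular, such a limit does not contain $E$.

Let $\pi$ be a uniformizer of $R$ and let $v\in V\backslash\pi V$. The
divisor of $v$ does not contain $X_0$, and its generic fiber is the
total transform of a line. By the above fact, $v$ does not vanish
identically on $E$. Hence
\begin{equation}\label{lem3:e1}
V/\pi V\longrightarrow H^0(E, \varphi(h))
\end{equation}
is injective. Since $\deg\varphi(h) = -K_X\cdot h = 3$, both sides have
dimension three and \eqref{lem3:e1} is bijective. So $V$ has no base
point on $E$. It defines a morphism to $\P^2_R$ from an open
neighborhood of $E$ in $\CX$, and this morphism embeds $E$ as a cubic.

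Let $\overline{e}_j$ be the closure of $e_j$ in $\CX$. It does not
contain $E$, and $\overline{e}_j\cdot E = -K_X\cdot e_j = 1$. So it
meets $E$ in a single point, whose class is $\varphi(e_j)$. The generic
fiber of $\overline{e}_j$ is dense in $\overline{e}_j$ and maps to
$y_j$. Hence this point maps to the specialization of $y_j$.
\end{proof}

Let $V_1$ and $V_2$ be the lattices given by the two degenerations in
\thmref{t3}. We claim that they are proportional. If not, there is a
basis $v_0, v_1, v_2$ of $V_1$ such that
\begin{equation}\label{s3:ss3:e1}
\pi^{a_0} v_0,\quad \pi^{a_1} v_1,\quad \pi^{a_2} v_2
\end{equation}
is a basis of $V_2$, with $a_0 < a_2$. Let $J_1$ be the set of indices
$j$ such that $y_j$ specializes, in the first coordinates, to a point of
the line $v_0 = 0$. Let $J_2$ be the set of $j$ such that it
specializes, in the second coordinates, to a point of the line
$\pi^{a_2} v_2 = 0$. If $j\not\in J_1$, then $(v_2/v_0)(y_j)\in R$, so
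\begin{equation}\label{s3:ss3:e2}
\frac{\pi^{a_2} v_2}{\pi^{a_0} v_0}(y_j)\in\pi R
\end{equation}
and $j\in J_2$. Therefore, $|J_i|\ge k/2$ for some $i$. A line meets the
cubic $E_i$ in at most three points. By \lemref{lem3}, the classes
$\varphi_i(e_j)$ then take at most $k/2 + 3$ distinct values. Together
with $\varphi_i(h)$ they generate the image of $\varphi_i$, so
$\rank\varphi_i\le k/2 + 4$. This contradicts \eqref{t3:e1} and proves
the claim.

So $E_1$ and $E_2$ are embedded in the same plane, and both pass through
the specializations of $y_1, ..., y_k$. Since $\rank\varphi_1 > 10$, at
least ten of these specializations are distinct, and the two cubics
coincide by B\'ezout's theorem. The resulting isomorphism
$\psi: E_1\to E_2$ satisfies $\psi^*\varphi_2(h) = \varphi_1(h)$ and, by
\lemref{lem3}, $\psi^*\varphi_2(e_j) = \varphi_1(e_j)$ for all $j$.
Hence $\varphi_1 = \psi^*\circ\varphi_2$, as required.

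\end{document}
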